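\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\title{Fano varieties with infinite fundamental group scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\P{\mathbf{P}}
\def\F{\mathbf{F}}
\def\arrow{\rightarrow}
\def\Spec{\operatorname{Spec}}
\def\Pic{\operatorname{Pic}}
\def\Gr{\operatorname{Gr}}
\def\h{\mathfrak{h}}
\def\sl{\mathfrak{sl}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\begin{document}
\maketitle

A variety with many rational curves tends to have few coverings. A smooth complex Fano variety is simply connected. In any characteristic, a smooth projective variety has finite \'etale fundamental group if it is unirational \cite{Serre59}, or more generally if it is rationally chain connected \cite{CL}. The latter class includes all smooth Fano varieties.

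In characteristic $p>0$, the \'etale fundamental group misses the torsors under infinitesimal groups such as $\mu_p$ and $\alpha_p$. Nori's fundamental group scheme $\pi^N(X)$ classifies torsors under all finite group schemes \cite{Nori}. Is $\pi^N(X)$ finite when $X$ is a smooth Fano variety? Is it finite when $X$ is a simply connected smooth projective variety?

There are reasons to expect so. Biswas showed that $\pi^N(X)$ is trivial when $X$ is separably rationally connected \cite{Biswas}. Esnault and Mehta showed that a simply connected smooth projective variety has no nontrivial stratified bundles \cite{EM}, so that the \'etale fundamental group does exert some control over infinitesimal structures. Finally, Antei and Biswas state that $\pi^N(X)$ is finite for every normal proper rationally chain connected variety, and in particular for Fano varieties \cite{AB}.

We show that the answer to both questions is no, in every characteristic $p>0$. In particular, the finiteness assertion of \cite{AB} does not hold. For each $h\geq 1$, we construct a smooth Fano variety $Y$ of Picard number 1 such that $\pi^N(Y)$ maps onto the $h$th Frobenius kernel of $SL(r)$ for {\it all} $r$ (Theorem \ref{fano}). There is also a unirational surface with this property (Theorem \ref{surface}). Both varieties are simply connected.

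What survives of finiteness is a bound on heights: for a normal projective rationally chain connected variety $X$, a single power of Frobenius kills the identity component of $\pi^N(X)$ (Proposition \ref{height}). Together these results say that a collection of finite connected group schemes occurs among the subquotients of $\pi^N$ of one smooth Fano variety if and only if their heights are bounded (Corollary \ref{subquotient}).

The examples have consequences for birational geometry over imperfect fields, where the natural objects are regular rather than smooth. Tanaka proved that geometrically integral regular del Pezzo surfaces form a bounded family \cite{Tanaka}. We find that, in every positive characteristic, there are regular Fano varieties of a fixed dimension and Picard number 1 with arbitrarily large anticanonical volume (Corollary \ref{volume}). We also obtain Mori fiber spaces over $\P^1$ with smooth total space and no section (Corollary \ref{section}).

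The construction starts with a purely inseparable quotient of $\P^n$. It is a variant of the quotient of $\P^3$ that Hirokado used to build a non-liftable Calabi-Yau threefold \cite{Hirokado}; see also \cite{Ekedahl}. Maddock used quotients by foliations to make regular del Pezzo surfaces with $H^1(X,O)\neq 0$ \cite{Maddock}. Our quotient has only finitely many bad points, and the change in the canonical class is independent of $n$. So a single hypersurface section, as in the Godeaux-Serre construction \cite{Serre58}, gives a smooth variety which is Fano for large $n$. The torsors come from the affine line, by pulling back the Frobenius isogeny of $SL(r)$. Infinitesimal torsors on the affine line have been studied by Otabe \cite{Otabe}. The point here is that they can be written down using polynomials whose degree is independent of $r$.

\section{Notation}
\label{notation}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Varieties are integral. A variety is {\it simply connected} if its \'etale fundamental group is trivial. A {\it regular Fano variety} over a field $K$ is a regular projective $K$-variety $X$ with $H^0(X,O)=K$ and $-K_X$ ample.

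A projective $k$-variety $X$ is {\it rationally chain connected} if, over every algebraically closed extension of $k$, any two points of $X$ are joined by a chain of rational curves. Smooth Fano varieties have this property \cite[section V.2]{Kollar}.

For a $k$-group scheme $G$, write $G_h$ for the kernel of the $h$th iterated relative Frobenius homomorphism. We say that $G$ has {\it height at most $h$} if $G=G_h$. Thus $SL(r)_h$ consists of the matrices $(g_{ij})$ in $SL(r)$ such that $(g_{ij}^{p^h})$ is the identity matrix. It is a finite connected group scheme of order $p^{h(r^2-1)}$.

Torsors are right torsors for the fppf topology. Let $X$ be a projective $k$-variety with a base point, which we omit from the notation. For a finite $k$-group scheme $G$, homomorphisms $\pi^N(X)\arrow G$ correspond to pointed $G$-torsors $T\arrow X$. The homomorphism is surjective (that is, faithfully flat) if and only if $H^0(T,O)=k$ \cite[Chapter II, Proposition 3]{Nori}. We also use that $\pi^N(\P^1)$ is trivial \cite[Chapter II]{Nori}. A {\it subquotient} of $\pi^N(X)$ means a quotient of a closed subgroup scheme of a finite quotient of $\pi^N(X)$.

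We need the Grothendieck-Lefschetz theorems for an arbitrary hypersurface $Z\subset \P^n$, possibly singular or non-reduced. Namely, for $n\geq 4$, $Z$ is simply connected and $\Pic(Z)=\Z\cdot O(1)$ \cite[Expos\'e XII, Corollaires 3.5 and 3.7]{SGA2}. Also $H^0(Z,O)=k$, because line bundles on $\P^n$ have no $H^1$.

\section{An inseparable quotient of projective space}
\label{quotient}

Fix $h\geq 1$ and put $Q=p^h$. Let $q$ be a multiple of $Q$ with $q\geq 80$, and let $n\geq 3$. For a vector $x=(x_0,\ldots,x_n)$, define
\begin{align*}
F(x)&=(x_0^Q,x_1^Q,x_2^Q,\ldots,x_n^Q),\\
\psi(x)&=(x_1^{q/Q},0,x_2^{q/Q},\ldots,x_n^{q/Q}),\\
\varphi(x)&=(x_1^q,0,x_2^q,\ldots,x_n^q).
\end{align*}
Thus $\varphi=\psi F=F\psi$. We also write $F$ for the induced endomorphisms of $\P^n$ and of the Grassmannian $\Gr$ of lines in $\P^n$.

Let $\Sigma\subset \P^n$ be the set where $x$ and $\varphi(x)$ are linearly dependent, and let $U=\P^n-\Sigma$. Suppose that $\varphi(x)=\lambda x$. If $\lambda=0$, then $x=[1,0,\ldots,0]$. If $\lambda\neq 0$, then $x_1=0$, hence $x_0=0$, and all the nonzero coordinates of $x$ have the same $(q-1)$st power. So $\Sigma$ is finite. It contains the point $[0,0,1,0,\ldots,0]$. Since $F$ commutes with $\varphi$, we have $F^{-1}(U)=U$.

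Define a closed subscheme of $U\times \Gr$ by
$$W=\{(y,\ell): \psi(y)\in \ell,\ y\in F(\ell)\}.$$
Here $\psi(y)\neq 0$, since $\varphi(y)\neq 0$ for $y$ in $U$. There is a morphism
$$\pi\colon U\arrow W,\qquad x\mapsto \big(F(x),\langle x,\varphi(x)\rangle\big).$$

\begin{lemma}
\label{W}
(1) The morphism $\pi$ is finite, flat, surjective, and purely inseparable of degree $Q$. The scheme $W$ is a smooth variety of dimension $n$.

(2) The scheme $R=U\times_W U$ consists of the pairs $(x,x')$ with
$$x'=x+\epsilon\,\varphi(x),\qquad \epsilon^Q=0.$$
For every form $g$ of degree $q-1$, the product $\epsilon\, g(x)$ is a regular function on $R$.

(3) We have $\pi^*K_W\cong O(-n-1+(Q-1)(q-1))$.
\end{lemma}

\begin{proof}
We work with points valued in an arbitrary local $k$-algebra. Let $P\arrow W$ and $P'\arrow W$ be the $\P^1$-bundles with fibers $\ell$ and $F(\ell)$. In terms of a basis of $\ell$, the map $F\colon P\arrow P'$ raises both homogeneous coordinates to the power $Q$. The point $y$ defines a section of $P'$. Its inverse image $D\subset P$ is therefore finite, flat, surjective, and purely inseparable of degree $Q$ over $W$.

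A point of $D$ is a triple $(y,\ell,x)$ with $(y,\ell)\in W$, $x\in \ell$, and $F(x)=y$. For such a triple, $x$ is in $U$ and $\varphi(x)=\psi(y)$ is in $\ell$. So $\ell=\langle x,\varphi(x)\rangle$. This identifies $D\arrow W$ with $\pi$. Regularity descends under faithfully flat morphisms, and so (1) follows.

For (2), a point with the same image as $x$ has the form $x'=ax+b\varphi(x)$, with $F(x')=a^QF(x)+b^Q\varphi(F(x))$ proportional to $F(x)$. Since $F(x)$ is in $U$, this means that $b^Q=0$. Then $a$ is a unit, and we can take $a=1$. Replacing the vector $x$ by $tx$ multiplies $\epsilon=b$ by $t^{1-q}$. That gives the last statement of (2).

For (3), the rank 2 bundle underlying $\ell$ pulls back to $O(-1)\oplus O(-q)$ on $U$, the summands being spanned by $x$ and $\varphi(x)$. So the relative tangent bundle $T_{P/W}$ restricts to $O(1-q)$ on $D=U$. The normal bundle of $D$ in $P$ is the pullback of $T_{P'/W}$, which is the $Q$th power of $T_{P/W}$. By adjunction, the relative dualizing sheaf of $\pi$ is $O((Q-1)(1-q))$. Since $K_U=O(-n-1)$, we get (3).
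\end{proof}

Bertini's theorem fails for base point free linear systems in characteristic $p$. So we exhibit a system on $W$ which defines an immersion and has degree independent of $n$.

\begin{lemma}
\label{system}
There is a linear system $\Lambda$ on $W$ which defines an immersion into projective space, and which pulls back to a system of forms of degree $Q(q+1)$ with no common zero on $\P^n$.
\end{lemma}

\begin{proof}
Let $A$ and $B$ be the line bundles on $W$ pulled back from $O(1)$ on $\P^n$ and on $\Gr$. For $(y,\ell)$ in $W$, the line $F(\ell)$ contains both $y$ and $F(\psi(y))=\varphi(y)$. So the $Q$th powers of the Pl\"ucker coordinates of $\ell$ are proportional to the coordinates of $y\wedge\varphi(y)$. This gives an isomorphism $B^{\otimes Q}\cong A^{\otimes (q+1)}$.

Let $\Lambda$ be spanned by the forms of degree $q+1$ in $y$ together with the forms of degree $Q$ in the Pl\"ucker coordinates. Each of these two subsystems has no base points on $W$, and together they define an immersion of $W$ into a product of two projective spaces. Hence $\Lambda$ defines an immersion.

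We have $\pi^*A=O(Q)$, and sections of $O(Q(q+1))$ on $U$ extend to $\P^n$ because $\Sigma$ is finite. The pullback of $\Lambda$ contains $x_i^{Q(q+1)}$ for every $i$.
\end{proof}

\section{Generators for Frobenius kernels}

Let $r\geq 2$, and write $E_{ij}$ for the $r\times r$ matrix units. Consider the four matrices
$$X_1=E_{12},\quad X_2=E_{21},\quad
X_3=\sum_{\substack{|i-j|=1\\ i\text{ odd}}}E_{ij},\quad
X_4=\sum_{\substack{|i-j|=1\\ i\text{ even}}}E_{ij}.$$
Each has square zero.

\begin{lemma}
\label{lie}
The matrices $X_1,\ldots,X_4$ generate the Lie algebra $\sl(r)$ over $k$.
\end{lemma}

\begin{proof}
Let $\h$ be the subalgebra they generate. It contains $\sl(2)$, in the upper left corner. Suppose that it contains $\sl(m)$ with $2\leq m<r$. Subtracting an element of $\sl(m)$ from $X_3+X_4$, we find that $\h$ contains
$$J=\sum_{m\leq i<r}(E_{i,i+1}+E_{i+1,i}).$$
So $\h$ contains $[E_{1m},J]=E_{1,m+1}$ and $[J,E_{m1}]=E_{m+1,1}$. Together with $\sl(m)$, these generate $\sl(m+1)$.
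\end{proof}

At least four of the integers $7,8,\ldots,13$ are prime to $p$. Let $a_1,\ldots,a_4$ be the four smallest. Their sum is at most 40, with equality for $p=2$. Define
$$\gamma(v)=(1+v^{a_1}X_1)(1+v^{a_2}X_2)(1+v^{a_3}X_3)(1+v^{a_4}X_4)
\in SL(r,\F_p[v]).$$
Both $\gamma$ and $\gamma^{-1}$ have degree at most 40, whatever the value of $r$.

\begin{lemma}
\label{generate}
Let $H$ be a closed subgroup scheme of $SL(r)_h$. Suppose that, for infinitely many $a\in k$, the element $\gamma(a)^{-1}\gamma(a+\epsilon)$ lies in $H(k[\epsilon]/(\epsilon^{p^h}))$. Then $H=SL(r)_h$.
\end{lemma}

\begin{proof}
Reducing modulo $\epsilon^2$ shows that the Lie algebra of $H$ contains infinitely many values of the polynomial $\gamma(v)^{-1}\gamma'(v)$, at distinct points of $k$. So it contains all the coefficients of that polynomial. Since $7\leq a_i\leq 13$, we have $\gamma\equiv 1+\sum v^{a_i}X_i \pmod{v^{14}}$, and hence
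$$\gamma(v)^{-1}\gamma'(v)\equiv \sum_{i=1}^4 a_iv^{a_i-1}X_i \pmod{v^{13}}.$$
The $a_i$ are distinct integers and are nonzero in $k$. By Lemma \ref{lie}, the Lie algebra of $H$ is $\sl(r)$. So the subgroup $H_1$ of $SL(r)_1$ has order $p^{r^2-1}$, which means that $H$ contains $SL(r)_1$. This proves the case $h=1$.

For $h>1$, raising matrix entries to the $p$th power identifies $SL(r)_h/SL(r)_1$ with $SL(r)_{h-1}$. Because $\gamma$ is defined over $\F_p$, this map takes $\gamma(a)^{-1}\gamma(a+\epsilon)$ to $\gamma(a^p)^{-1}\gamma(a^p+\epsilon^p)$. The homomorphism $k[\delta]/(\delta^{p^{h-1}})\arrow k[\epsilon]/(\epsilon^{p^h})$ given by $\delta\mapsto\epsilon^p$ is injective. So the image of $H$ in $SL(r)_{h-1}$ satisfies the hypothesis of the lemma, and we conclude by induction.
\end{proof}

\section{Construction of torsors}

We return to the notation of section \ref{quotient}. Let $G$ be a finite $k$-group scheme. A {\it cocycle} is a morphism $c\colon R\arrow G$ such that
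$$c(x,x'')=c(x,x')\,c(x',x'')$$
on $U\times_W U\times_W U$. By faithfully flat descent, a cocycle determines a $G$-torsor $T\arrow W$, with a section $s$ over $U$ such that $s(x')=s(x)c(x,x')$.

Let $v$ be the rational function $x_0/x_1$ on $U$.

\begin{lemma}
\label{cocycle}
For every $r\geq 2$, the formula
$$c(x,x')=\gamma(v(x))^{-1}\gamma(v(x'))$$
defines a cocycle $c\colon R\arrow SL(r)_h$.
\end{lemma}

\begin{proof}
The issue is to show that $c$ has no pole along $x_1=0$. By Lemma \ref{W}, we have $x_0'=x_0+\epsilon x_1^q$ and $x_1'=x_1$ on $R$. So $v(x')=v+\epsilon x_1^{q-1}$, where $v=v(x)$. Write
$$\gamma(v)^{-1}\gamma(v+u)=1+\sum_{j\geq 1}c_j(v)u^j.$$
The entries of $c_j$ are polynomials of degree at most $79\leq q-1$. Therefore the entries of $g_j(x):=x_1^{q-1}c_j(x_0/x_1)$ are forms of degree $q-1$. Where $x_1\neq 0$, we have
$$c(x,x')=1+\sum_{j\geq 1}\big(\epsilon\, g_j(x)\big)\big(\epsilon\, x_1^{q-1}\big)^{j-1}.$$
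The right side is regular on all of $R$, by Lemma \ref{W}.

The schemes $R$ and $U\times_W U\times_W U$ are flat over $U$, and so the open set $x_1\neq 0$ is schematically dense in each. Hence the equation $\det c=1$ and the cocycle identity hold everywhere. Finally, the entries of $c-1$ have $Q$th power zero, because $\epsilon^Q=0$.
\end{proof}

\begin{lemma}
\label{onto}
Let $Y$ be a projective $k$-variety with a morphism $Y\arrow W$, and let $Z=Y\times_W U$. Assume that $H^0(Z,O)=k$.

(1) Let $c\colon R\arrow G$ be a cocycle whose pullback to $Z\times_Y Z$ does not factor through any proper closed subgroup scheme of $G$. Then the corresponding torsor $T_Y\arrow Y$ has $H^0(T_Y,O)=k$.

(2) Suppose that the function $v$ takes infinitely many values on $Z(k)$. Then $\pi^N(Y)$ maps onto $SL(r)_h$ for every $r\geq 2$.
\end{lemma}

\begin{proof}
The section $s$ gives a faithfully flat morphism $Z\times G\arrow T_Y$. Since $H^0(Z,O)=k$, a regular function on $T_Y$ pulls back to a function $f$ on $G$. The equation $s(x')g=s(x)c(x,x')g$ shows that $f(c(x,x')g)=f(g)$ on $(Z\times_Y Z)\times G$. So the pullback of $c$ factors through the stabilizer of $f$ under left translation, which is a closed subgroup scheme of $G$. By assumption, the stabilizer is $G$. So $f$ is constant, proving (1).

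For (2), take the cocycle of Lemma \ref{cocycle}, and suppose that its pullback to $Z\times_Y Z$ factors through a closed subgroup scheme $H$. Consider a $k$-point of $Z$ with image $[a,1,x_2,\ldots,x_n]$ in $U$. The fiber of the first projection $Z\times_Y Z\arrow Z$ over this point is $\Spec k[\epsilon]/(\epsilon^Q)$, and $c$ restricts there to $\gamma(a)^{-1}\gamma(a+\epsilon)$. Infinitely many values of $a$ occur. So $H=SL(r)_h$ by Lemma \ref{generate}. Now apply (1) and Nori's criterion from section \ref{notation}.
\end{proof}

\section{Fano varieties and unirational surfaces}

\begin{theorem}
\label{fano}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $h\geq 1$. Let $q$ be a multiple of $p^h$ with $q\geq 80$. For every $d\geq (2p^h-1)q$, there is a simply connected smooth Fano variety $Y$ over $k$, of dimension $d$ and Picard number 1, such that $\pi^N(Y)$ maps onto $SL(r)_h$ for every $r\geq 2$. In particular, $\pi^N(Y)$ is infinite.
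\end{theorem}

For example, this gives a Fano variety of dimension 240 in characteristic 2. We have not tried to minimize the dimension.

\begin{proof}
Take $n=d+1$, and let $Y\subset W$ be a general member of the linear system $\Lambda$ of Lemma \ref{system}. Since $\Lambda$ defines an immersion, $Y$ is smooth by Bertini's theorem. The corresponding form of degree $Q(q+1)$ on $\P^n$ does not vanish at any point of the finite set $\Sigma$. So $Z=\pi^{-1}(Y)$ is a hypersurface in $\P^n$ which is disjoint from $\Sigma$. In particular, $Z$ is projective and $H^0(Z,O)=k$.

The morphism $Z\arrow Y$ is a finite flat universal homeomorphism. So $Y$ is proper and connected. Being also smooth and quasi-projective, $Y$ is a smooth projective variety. It follows that $Z$ is irreducible. Since $Z$ is simply connected, so is $Y$. Taking norms shows that the kernel of $\Pic(Y)\arrow \Pic(Z)=\Z$ is killed by $Q$. So $Y$ has Picard number 1.

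By adjunction and Lemma \ref{W}, the pullback of $K_Y$ to $Z$ is $O(e)$, where
$$e=-n-1+(Q-1)(q-1)+Q(q+1)=(2Q-1)q-n.$$
This is negative. Ampleness can be checked after a finite surjective morphism, and so $Y$ is Fano.

If $v$ took only finitely many values on $Z(k)$, then the irreducible hypersurface $Z$ would be supported on one of the hyperplanes $x_1=0$ or $x_0=ax_1$. That is impossible, since all these hyperplanes contain the point $[0,0,1,0,\ldots,0]$ of $\Sigma$. Lemma \ref{onto} completes the proof.
\end{proof}

A simply connected smooth projective curve is $\P^1$. So the following example has the lowest possible dimension.

\begin{theorem}
\label{surface}
For every $h\geq 1$, there is a simply connected unirational smooth projective surface $Y$ over $k$ such that $\pi^N(Y)$ maps onto $SL(r)_h$ for every $r\geq 2$.
\end{theorem}

\begin{proof}
Take $n=3$. Let $m$ be a power of $p$ greater than $q+1$. For $b\in k$, put
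$$g=x_0^m+bx_2^m+x_1^{m-q-1}(x_1^qx_2-x_2^qx_0),$$
and let $Z_0\subset\P^3$ be the surface $x_3^m=g$. It is integral, because $g$ is not a $p$th power. It does not contain $[1,0,0,0]$. The other points of $\Sigma$ have the form $[0,0,x_2,x_3]$, and such a point lies on $Z_0$ only if $x_3^m=bx_2^m$. So we can choose $b$ such that $Z_0$ is contained in $U$.

When $\epsilon^Q=0$, the substitution $x\mapsto x+\epsilon\varphi(x)$ fixes $x_1$, all $Q$th powers, and the form $x_1^qx_2-x_2^qx_0$. So it fixes $x_3^m-g$. By Lemma \ref{W} and descent, $Z_0=\pi^{-1}(Y_0)$ for a closed subscheme $Y_0\subset W$, which is an integral projective surface. Let $Y\arrow Y_0$ be a resolution of singularities.

The extensions
$$k(Y)\subset k(Z_0)\subset k\big((x_0/x_1)^{1/m},(x_2/x_1)^{1/m}\big)$$
are purely inseparable. So there is a purely inseparable dominant morphism to $Y$ from a smooth projective rational surface $S$. Thus $Y$ is unirational. A connected \'etale cover of $Y$ remains connected over $S$, and so $Y$ is simply connected.

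The scheme $Z=Y\times_W U$ is finite and flat over $Y$, with generic fiber $\Spec k(Z_0)$. So $Z$ is integral, and $H^0(Z,O)=k$. The function $v$ is not constant on $Z$, since $Z$ maps onto the plane with coordinates $x_0,x_1,x_2$. So Lemma \ref{onto} applies.
\end{proof}

The example shows why Serre's argument for unirational varieties does not extend to $\pi^N$. A dominant morphism of smooth projective varieties has image of finite index on \'etale fundamental groups. Here $\pi^N(S)$ is trivial while $\pi^N(Y)$ is infinite.

\section{Bounded height}

The varieties above depend on $h$. We now show that this cannot be avoided.

\begin{proposition}
\label{height}
Let $X$ be a normal projective rationally chain connected variety over $k$. Then there is an integer $h$ such that, for every finite quotient $G$ of $\pi^N(X)$, the identity component of $G$ has height at most $h$.
\end{proposition}

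\begin{proof}
Let $K=k(X)$. Over some finite extension $L$ of $K$, there is a chain of morphisms $\P^1_L\arrow X$, linked at $L$-rational points, which joins the base point to the generic point of $X$. Choose $h$ such that the compositum $KL^{p^h}$ is separable over $K$.

Let $T\arrow X$ be the torsor associated to a surjection $\pi^N(X)\arrow G$. Every $G$-torsor $E\arrow \P^1_L$ becomes trivial over $\overline{L}$. Hence the natural map $E\arrow \P^1_L\times_L \Spec H^0(E,O)$ is an isomorphism, as can be checked over $\overline{L}$. In particular, the fibers of $E$ over any two $L$-points are isomorphic. The fiber of $T$ over the base point has a rational point. Moving along the chain, we find that the generic fiber $T_K$ has an $L$-point.

Put $G'=G/G_h$ and $T'=T/G_h$. The $h$th relative Frobenius morphism of $T_K$ induces a closed immersion $T'_K\arrow (T_K)^{(p^h)}$, and it takes our $L$-point to a point with coordinates in $KL^{p^h}$. So $T'_K$ has a point over a separable extension of $K$.

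Let $N$ be the identity component of $G'$, and let $X'=T'/N$. Then $X'$ is a connected \'etale cover of $X$, hence a normal variety. The $N$-torsor $T'\arrow X'$ is a finite universal homeomorphism. So the function field of $T'_{\text{red}}$ is purely inseparable over $k(X')$. By the previous paragraph, it is also separable. Thus $T'_{\text{red}}\arrow X'$ is finite and birational, hence an isomorphism. This gives a section, and so $T'\cong X'\times N$. But $H^0(T',O)=k$, because $\pi^N(X)$ maps onto $G'$. Therefore $N$ is trivial. That is, $G/G_h$ is \'etale.
\end{proof}

\begin{corollary}
\label{subquotient}
For a collection $\mathcal{C}$ of finite connected $k$-group schemes, the following are equivalent.

(1) The members of $\mathcal{C}$ have bounded height.

(2) There is a smooth Fano variety $X$ such that every member of $\mathcal{C}$ is a subquotient of $\pi^N(X)$.

(3) There is a unirational smooth projective surface with the same property.

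(4) There is a normal projective rationally chain connected variety with the same property.
\end{corollary}

\begin{proof}
A finite group scheme of height at most $h$ embeds in $SL(r)$ for some $r$, and then it lies in $SL(r)_h$. So (1) implies (2) and (3), by Theorems \ref{fano} and \ref{surface}. Each of these implies (4). A connected subquotient of a finite group scheme is a subquotient of its identity component. So (4) implies (1), by Proposition \ref{height}.
\end{proof}

\begin{question}
Does the conclusion of Proposition \ref{height} hold for every simply connected smooth projective variety over $k$?
\end{question}

\section{Fano varieties over imperfect fields}

The total space of an infinitesimal torsor is often singular or non-reduced. But its generic twist is regular. Applied to the torsors of Theorem \ref{fano}, this gives regular Fano varieties.

\begin{corollary}
\label{volume}
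Let $K=k(t_1,t_2,\ldots)$ be the rational function field in countably many variables. For every $d$ which is sufficiently large in terms of $p$, there are regular Fano varieties $X$ over $K$, of dimension $d$ and Picard number 1, with $(-K_X)^d$ arbitrarily large.
\end{corollary}

\begin{proof}
Let $Y$ be given by Theorem \ref{fano} with $h=1$. For $r\geq 2$, let $G=SL(r)_1$, and let $T\arrow Y$ be a $G$-torsor with $H^0(T,O)=k$. Let
$$E=(T\times SL(r))/G$$
be the induced $SL(r)$-torsor over $Y$. Then $E$ is a smooth variety, and $K_E$ is the pullback of $K_Y$. Put $B=SL(r)/G\cong SL(r)$. The natural morphism $E\arrow Y\times B$ is finite, flat, and purely inseparable of degree $p^{r^2-1}$.

Let $X$ be the generic fiber of $E\arrow B$. It is a regular variety over $k(B)$, with a finite purely inseparable morphism onto $Y_{k(B)}$. So it is projective with Picard number 1. Over the extension $k(SL(r))$ of $k(B)$, it becomes isomorphic to $T$. Hence $H^0(X,O)=k(B)$. The canonical bundle of $X$ over $k(B)$ is the pullback of $K_Y$. So $X$ is Fano, and
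$$(-K_X)^d=p^{r^2-1}(-K_Y)^d.$$
Finally, $B$ is rational, and so $K$ is isomorphic to a purely transcendental extension of $k(B)$. Extending scalars to $K$ preserves all these properties of $X$.
\end{proof}

In characteristic zero, a fibration of a smooth projective variety over a curve whose general fiber is Fano has a section, by Graber-Harris-Starr \cite{GHS}. De Jong and Starr proved the corresponding statement in characteristic $p$ for smooth separably rationally connected fibers \cite{dJS}. For arbitrary Mori fiber spaces, the statement fails in every positive characteristic.

\begin{corollary}
\label{section}
For every $h\geq 1$, there is a smooth Fano variety $X$ over $k$ of Picard number 2, with a morphism $f\colon X\arrow \P^1$ such that $f_*O=O$ and two fibers of $f$ have multiplicity $p^h$. The generic fiber of $f$ is a regular Fano variety over $k(t)$ on which every closed point has degree divisible by $p^h$.
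\end{corollary}

\begin{proof}
Let $Y$ and $Z$ be as in the proof of Theorem \ref{fano}, and put $u=x_2/x_1$. Then
$$u(x')/u(x)=1+\epsilon x_2^{q-1}$$
is a cocycle $R\arrow \mu_Q$. The hypersurface $Z$ is not supported on the hyperplane $x_2=0$, since that hyperplane meets $\Sigma$. Over a point of $Z$ with $x_2\neq 0$, the cocycle restricts to an isomorphism of schemes $\Spec k[\epsilon]/(\epsilon^Q)\arrow\mu_Q$. By Lemma \ref{onto}, the resulting $\mu_Q$-torsor $T\arrow Y$ has $H^0(T,O)=k$.

Let $\mu_Q$ act on $\P^1$ by scaling, and define $X=(T\times\P^1)/\mu_Q$. This is a $\P^1$-bundle over $Y$, with disjoint sections $D_0$ and $D_\infty$. Let $f$ be the projection to $\P^1/\mu_Q\cong \P^1$. Then $f^*(0)=QD_0$ and $f^*(\infty)=QD_\infty$. The other closed fibers are isomorphic to $T$, and so $f_*O=O$.

The class $-K_X$ is the sum of $D_0+D_\infty$ and the pullback of $-K_Y$. So $-QK_X$ is the pullback of an ample divisor under the finite morphism $X\arrow Y\times \P^1$. Thus $X$ is Fano. A curve $C$ in $X$ has degree $Q(C\cdot D_0)$ over $\P^1$, which gives the last statement.
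\end{proof}

The construction does not produce a smooth generic fiber, and so it leaves the following question open.

\begin{question}
Does every smooth Fano variety over $k(t)$ have a rational point?
\end{question}

\end{document}
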